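\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{ithm}{Theorem}\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathcal C}\newcommand{\E}{\mathcal E}\newcommand{\OO}{\mathcal O}
\newcommand{\U}{\mathcal U}\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}
\newcommand{\PP}{\mathcal P}\newcommand{\Se}{\mathsf S}\newcommand{\D}{\mathbf D}
\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Est}{E_{\rm st}}
\DeclareMathOperator{\Perf}{Perf}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Supp}{Supp}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Derived equivalences of log terminal varieties and stringy Hodge numbers}
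\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Derived equivalent smooth projective complex varieties are expected to have the same Hodge numbers. Following Kawamata's view of the minimal model program, Popa \cite{popa} asked whether this persists for singular varieties. He posed the problem first for quotient singularities and orbifold Hodge numbers, and then for log terminal singularities and Batyrev's stringy Hodge numbers. We answer both questions in every dimension, provided that the canonical class or the Albanese map is not too degenerate.

The category that should be attached to a log terminal variety is not known in general, so we allow a range of choices, called \emph{crepant models} (\S1.1). The main requirement is that a power of the Serre functor be given by the canonical class. Examples are the derived category of the associated orbifold, perfect complexes on the canonical covering stack, and noncommutative crepant resolutions.

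\begin{ithm}\label{main}
Let $X$ and $Y$ be projective log terminal complex varieties with quasi-equivalent crepant models, and let $n=\dim X$. Then
$$\Est(X;u,v)=\Est(Y;u,v)$$
in each of the following cases.

\noindent (i) $K_X^{n-2}\not\equiv0$, or $K_X$ or $-K_X$ has Iitaka dimension at least $n-2$; and both models are orbifolds in codimension two (which is automatic if $X$ and $Y$ are terminal).

\noindent (ii) $K_X^{n-1}\not\equiv0$, or $K_X$ or $-K_X$ has Iitaka dimension at least $n-1$.

\noindent (iii) The Albanese maps of $X$ and $Y$ have general fibers of dimension at most one.
\end{ithm}

The stringy $E$-functions here need not be polynomials. For quotient singularities they encode the orbifold Hodge numbers, including those with fractional indices.

\begin{icor}\label{orb}
Let $\X$ and $\Y$ be the orbifolds associated to projective varieties $X$ and $Y$ of dimension $n$ with quotient singularities, and assume $\D(\X)\simeq\D(\Y)$. If $K_X$ is as in (i), or if (iii) holds, then $h^{p,q}_{\rm orb}(\X)=h^{p,q}_{\rm orb}(\Y)$ for all $p,q\in\QQ$.
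\end{icor}

For Gorenstein terminal threefolds no hypothesis on $K_X$ is needed.

\begin{icor}\label{three}
Projective Gorenstein terminal threefolds with equivalent bounded derived categories of coherent sheaves have the same stringy $E$-function.
\end{icor}

In the smooth setting, Hodge numbers were shown to be derived invariants for varieties of general type \cite{kaw}, threefolds \cite{PS}, fourfolds \cite{ant} and holomorphic symplectic varieties \cite{abu}. The last paper also treats $h^{2,0}$ in general, and \cite{CP} treats the $h^{0,q}$ in maximal Albanese dimension. For orbifolds, \cite{popa} gives the sums $\sum_{p-q=i}h^{p,q}_{\rm orb}$, the irregularity, and the Gorenstein case up to dimension three. Konovalov \cite{kon} treats the mixed Hodge numbers of several classes of singular varieties of dimension at most four. Most of these results come from the action of an equivalence on cohomology. The stringy $E$-function also depends on discrepancies, and we reach it through $p$-adic integration instead.

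In \S1 we fiber $X$ and $Y$ rationally over a common base, with derived equivalent fibers of torsion canonical class. This develops Kawamata's proof that derived equivalent varieties of general type are $K$-equivalent \cite{kaw}, and its relative form due to Toda \cite{toda}. In \S2 we compare the $p$-adic volumes of the fibers, with no assumption on their reduction. For abelian fibers this rests on a computation of Groechenig--Wyss--Ziegler \cite{GWZ}; see also the thesis of Angelinos \cite{ang} on derived equivalent abstract Hitchin systems. For K3 fibers we first compare certain symmetric powers. There we integrate an obstruction gerbe over families of Jacobians, a device taken from \cite{GWZ,COW} (see also \cite{GWZ2}). We then recover the volume of a surface from those of its symmetric powers. The results above are deduced in \S3, and \S4 describes what remains open.

\section{The fibration attached to an equivalence}

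\subsection{Crepant models}
Let $X$ be a projective log terminal variety of dimension $n$. Let $\C$ be a proper, idempotent complete, pretriangulated dg category over $\CC$, with a classical generator $G$, a Serre functor $\Se$, and a module structure over $\Perf(X)$. For $U\subset X$ open put $\C|_U=\C\otimes_{\Perf(X)}\Perf(U)$. This defines supports of objects, and $\C|_U$ is the idempotent completed quotient of $\C$ by the objects supported off $U$.

The category $\C_x$ of objects supported at a closed point $x$ is generated by $\kappa_x\otimes G$, where $\kappa_x$ is a perfect complex with support $\{x\}$. An object is left, or equivalently right, orthogonal to $\C_x$ exactly when its support misses $x$.

We call $\C$ a \emph{crepant model} of $X$ if:

\noindent (a) On some open $X^\circ\supset X_{\rm reg}$ with quotient singularities, the module $\C|_{X^\circ}$ is $\Perf(\X^\circ)$, where $\X^\circ$ is the associated orbifold.

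\noindent (b) Each $\C_x$ is nonzero and has no orthogonal decomposition.

\noindent (c) $\Se^r\simeq(-\otimes\OO(rK_X))[rn]$ as module functors, for some $r>0$ with $rK_X$ Cartier.

\noindent The model is an \emph{orbifold in codimension two} if $X\setminus X^\circ$ can be taken of codimension at least $3$. In the examples of the Introduction, (c) is Grothendieck duality. Condition (b) holds because the stabilizers act faithfully, or because the completed local orders are prime.

The orbifold $\U$ over an open $U\subset X^\circ$ has ${\rm HH}^{<0}(\U)=0$ and ${\rm HH}^0(\U)=\OO(U)$. Over $X^\circ$, duality identifies $\Se$ with $-\otimes\omega[n]$. So the isomorphism in (c) is the obvious one there up to a unit on $X^\circ$, that is, up to a constant.

\subsection{Leaves}
Fix a quasi-equivalence $\Phi:\C\to\C'$ of crepant models of $X$ and $Y$. Choose a common $r$, and put $M=\OO(rK_X)$ and $M'=\OO(rK_Y)$. Define a complex $\E$ on $X\times Y$ by
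$$\mathbf R\Gamma(\E\otimes(P\boxtimes Q))=\mathbf R{\rm Hom}\big(G',Q\otimes\Phi(P\otimes G)\big)$$
for perfect $P$ and $Q$. These spaces are finite dimensional, so $\E$ is bounded and coherent. Since $\Phi$ commutes with Serre functors, (c) gives
$$\alpha:\E\otimes M\xrightarrow{\sim}\E\otimes M'[r(\dim Y-n)].$$
By boundedness, $\dim Y=n$.

Let $Z=\Supp\E$, and let $W$ be the normalization of a component of $Z$. Some cohomology sheaf of $\E$ pulls back to a sheaf of rank $k>0$ on $W$. Taking reflexive determinants, $\alpha$ induces
\begin{equation}\label{det}
M^{k}|_W\simeq M'^{k}|_W .
\end{equation}
The set $Z$ generates an equivalence relation on $X\sqcup Y$. We call the intersections of its classes with $X$ and with $Y$ the \emph{leaves}.

\begin{proposition}\label{leaves}
There are dense opens $U\subset X$ and $U'\subset Y$, with proper maps to a smooth affine variety $B$, whose fibers over each point are corresponding leaves. The functor $\Phi$ induces $\C|_U\simeq\C'|_{U'}$. The fibers are log terminal with torsion canonical class. If $d$ is their dimension, then $K_X^{n-d+1}\equiv0$ and $\kappa(X,\pm K_X)\le n-d$.
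\end{proposition}

\begin{proof}
We have $(x,y)\in Z$ exactly when $\Phi(\C_x)$ and $\C'_y$ are not orthogonal. Thus the fiber $Z_x$ is the support of $\Phi(\C_x)$, which is nonempty and connected by (b). The same holds for $Z_y$.

By Campana's theorem \cite[IV.4.16]{kol}, the chain-equivalence classes of a proper covering family of connected subschemes of a normal proper variety are, on a dense open set, the fibers of a proper morphism. Apply this to $X$ and to $Y$. The closed correspondence $Z$ matches their leaves bijectively, and it matches open unions of leaves. After shrinking, the two bases are therefore the same, and $\Phi$ matches the objects supported off $U$ and off $U'$. This gives the first two assertions.

The pairs joined by chains of length at most $j$ form a closed set. Since $\CC$ is uncountable, any irreducible family of equivalent pairs lies in one of these sets. This applies in particular to $U\times_BU$ and to its closure.

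Let $\Gamma$ be a curve in any leaf of $X$. Its generic point is then joined to a constant point by a chain defined over $\overline{\CC(\Gamma)}$. By \eqref{det}, the heights (normalized degrees) attached to $K_X$ and $K_Y$ agree along the chain. Hence $K_X\cdot\Gamma=0$. A general leaf is log terminal, so its canonical class is torsion \cite{amb}. The bound on Iitaka dimensions follows.

Finally, choose a normal modification $\pi:\bar U\to X$ that is equidimensional over a smooth projective model $\bar B$ of $B$. The fiber product $\bar U\times_{\bar B}\bar U$ is the closure of its generic fiber, so every fiber maps into a leaf. Thus $\pi^*K_X$ is torsion on the generic fiber and numerically trivial on all fibers. By Zariski's lemma it is $\QQ$-linearly pulled back from $\bar B$, which has dimension $n-d$.
\end{proof}

From now on assume one of the hypotheses of Theorem \ref{main}. In case (i) we have $d\le2$, and in case (ii) we have $d\le1$. In both, a dimension count shows that general leaves lie in $X^\circ$ and $Y^\circ$.

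In case (iii) a general leaf has irregularity at least $d-1$. Its Albanese map is surjective and becomes a product after a finite \'etale base change \cite{amb}, so the Albanese fiber is a point or an elliptic curve. The leaf is therefore smooth, lies in the smooth locus, and has an abelian variety as canonical cover.

In all cases we may thus assume that $\Phi$ induces $\Perf(\U)\simeq\Perf(\U')$, where $\U$ and $\U'$ are orbifolds, smooth and proper over $B$.

\subsection{Volume forms on the leaves}
A volume form on a smooth proper $d$-fold is an isomorphism ${\rm id}\to\Se[-d]$. An equivalence therefore takes it to a volume form on the other side, and we say that the two forms \emph{correspond}. The \emph{norm} of a form $s$ is $|\int s\wedge\bar s|$.

\begin{lemma}\label{norm}
Corresponding volume forms on smooth projective complex varieties have the same norm.
\end{lemma}

\begin{proof}
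The correspondence is the map induced on ${\rm HH}_d=H^{d,0}$. By \cite[Theorem 1.2]{MS} it agrees up to sign with the cohomological Fourier--Mukai transform, which is real and preserves the Mukai pairing.
\end{proof}

Fix a generator $\beta$ of $\omega_B$, shrinking $B$ when necessary.

\begin{proposition}\label{forms}
There are an integer $m$, which we may assume divides $r$, and generators $t$ of $\omega^m_{\U/B}$ and $t'$ of $\omega^m_{\U'/B}$, with the following properties.

\noindent (1) Put $\theta=t^{r/m}\beta^r$ and $\theta'=t'^{r/m}\beta^r$. Over $U\times U'$, the map $\alpha$ is a constant multiple of ${\rm id}_\E\otimes(\theta\mapsto\theta')$.

\noindent (2) Over a dense open $T\subset B\times\mathbb G_m$, with coordinate $c$ on $\mathbb G_m$, the cyclic covers $\xi^m=ct$ and $\xi^m=ct'$ are fiberwise birational to smooth projective families $S,S'\to T$. These are $T$-linearly Fourier--Mukai equivalent. Their fibers are all abelian varieties or all K3 surfaces, and the tautological forms $s$ and $s'$ have equal norms.
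\end{proposition}

\begin{proof}
An $\OO(B)$-linear structure on $\Perf(\U)$ is an $E_2$-map from $\OO(B)$ to its Hochschild cochains. As ${\rm HH}^{<0}=0$, this is just a ring map to ${\rm HH}^0=\OO(B)$. The automorphism of $\OO(B)$ induced by $\Phi$ respects supports, so it is the identity. Hence $\Phi$ is $B$-linear and commutes with the relative Serre functors.

The canonical bundles of the fibers therefore have the same order $m$. Choose $t$, and let $t'$ correspond to it. The absolute and relative Serre functors give two commutation isomorphisms with $\Phi$ over $B$, which differ by a unit on $B$. For objects supported on a closed fiber, both are characterized by preserving traces, and the absolute trace is the relative trace followed by the residue on $B$. So the unit is $1$. With the end of \S1.1, this proves (1).

The cover $\xi^m=ct$ is defined by an algebra $\bigoplus_{i=0}^{m-1}\omega^{-i}$. Placed on the diagonal, this is an algebra for convolution of kernels, and conjugation by $\Phi$ takes it to the algebra defined by $ct'$. All convolution powers are sheaves, so there are no higher compatibilities to check. Passing to modules gives an equivalence of the covers, under which $s$ and $s'$ correspond.

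In case (iii), or if $d\le1$, the fibers of these covers are abelian varieties. If $d=2$ they are orbifold surfaces with trivial canonical bundle, and we take minimal resolutions of the coarse spaces. The McKay equivalence \cite{CT} has a canonical kernel, so it exists over an open subset of $B\times\mathbb G_m$. It is generically the identity, so it respects the forms. The resulting surfaces are K3 or abelian, of the same type on both sides. Lemma \ref{norm} finishes the proof.
\end{proof}

\section{$p$-adic volumes of Fourier--Mukai partners}

\subsection{The statement}
Let $K$ be a finite extension of $\QQ_p$ with residue field $\mathbb F_q$. A top form $s$ on a smooth $K$-variety $V$ defines a measure on $V(K)$, normalized so that $\OO_K$ has measure one. We write $\vol(V(K),s)$ for its total mass.

We say that a statement about complex varieties holds \emph{$p$-adically} if the data are defined over a finitely generated ring $R\subset\CC$ for which it holds after every base change $R\to\OO_K$. By enlarging $R$ we may assume that $p$ is large and that any given nonzero constant is a unit.

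\begin{theorem}\label{volumes}
Let $S,S'\to T$ be smooth projective families of abelian varieties (possibly without a section) or of K3 surfaces over a complex variety. Suppose they are $T$-linearly Fourier--Mukai equivalent, and let $s,s'$ be relative volume forms with equal norms. Then, after shrinking $T$, we have $p$-adically
$$\vol(S_b(K),s)=\vol(S'_b(K),s')\quad\text{for all }b\in T(K).$$
\end{theorem}

The point $b$ need not be integral, so arbitrarily bad reduction is allowed. Two relative volume forms on one family whose norms have constant ratio differ by a constant. They therefore give the same volumes $p$-adically.

We use the following facts about Tate duality \cite{mil,lic}. For a smooth projective geometrically connected $V$ over $K$, let ${\rm ob}:\Pic_V(K)\to{\rm Br}(K)=\QQ/\ZZ$ be the obstruction to representing a class by a line bundle.

\noindent (T1) If $V$ is a torsor under an abelian variety $A$, then ${\rm ob}$ on $\Pic^0_V(K)=\hat A(K)$ is, up to sign, the Tate pairing with $[V]$. So it vanishes exactly when $V(K)\ne\emptyset$.

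\noindent (T2) If $C$ is a curve of genus $g\ge2$, then ${\rm ob}$ vanishes on $\Pic^0_C(K)$ exactly when $\Pic^1_C(K)\neq\emptyset$. In that case the index of $C$ divides $2$, so $2\,{\rm ob}=0$. Moreover $\Pic^{g-1}_C(K)$ is never empty.

\subsection{Abelian fibers}
Here $S$ and $S'$ are torsors under abelian schemes $A$ and $A'$. Conjugation of kernels gives the Rouquier isomorphism $A\times\hat A\simeq A'\times\hat A'$ (see \cite{PS}). It is canonical, so it is defined over the same field as the equivalence.

Suppose $S_b(K)\neq\emptyset$. Then every $K$-point of $A_b\times\hat A_b$ is represented by a kernel over $K$. By conjugation the same holds for $S'_b$. In particular, every point of $\Pic^0_{S'_b}(K)$ comes from a line bundle, and (T1) gives $S'_b(K)\ne\emptyset$. By symmetry it remains to compare $A_b$ and $A'_b$.

Choose a polarization $\lambda:A\to\hat A$, and define $\hat s$ by $\lambda^*\hat s=s$. We recall from \cite{GWZ} why $A_b$ and $\hat A_b$ have equal volumes when $p\nmid\deg\lambda$. The kernel $H$ of $\lambda$ is self-dual. Let $I=\hat A_b(K)/\lambda A_b(K)$. The Kummer sequence and Tate duality give $\#H^1(K,H)=(\#I)^2$, while the local Euler characteristic formula gives $\#H^1(K,H)=(\#H(K))^2$. The ratio of the two volumes is $\#H(K)/\#I=1$.

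Define $\hat s'$ in the same way. The norms of $s\wedge\hat s$ and $s'\wedge\hat s'$ have constant ratio. The Rouquier isomorphism now gives $\vol(A_b(K),s)^2=\vol(A'_b(K),s')^2$, as required.

\subsection{Symmetric powers of K3 surfaces}
We give $\Sym^gS_b$ the volume form induced by $s$ on its smooth locus.

\begin{proposition}\label{sym}
In the K3 case, for every $N_0\ge1$ there is a $g>1$ with $g\equiv1\bmod N_0$ such that, after shrinking $T$, we have $p$-adically
$$\vol((\Sym^gS_b)(K))=\vol((\Sym^gS'_b)(K))\quad\text{for all }b\in T(K).$$
\end{proposition}

\begin{proof}
In the first two steps, $S$ and $S'$ denote the generic fibers, over $k=\CC(T)$. We use Mukai's theory of sheaves on K3 surfaces \cite{HL,huy}.

\emph{Step 1: we may assume that the kernel $\PP$ is a flat family of $\mu_H$-semistable torsion-free sheaves $\PP_y$, $y\in S'$, with $H$ ample and defined over $k$.}

Let $w=(\rho,c_1,\sigma)$ be the Mukai vector on $S$ corresponding to a point of $S'$. Using line bundles over $k$, the spherical twist in $\OO_S$ and shifts, we arrange $\rho>0$. The object corresponding to $\OO_{S'}$ is defined over $k$ and pairs to $\pm1$ with $w$. Let $H$ be its determinant plus a large multiple of $\rho$ times an ample class. Then $\gcd(\rho,c_1\cdot H,\sigma)=1$, so $M_H(w)$ is a K3 surface parametrizing stable sheaves. The same object shows that it has a universal family over $k$.

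The resulting equivalence between $M_H(w)$ and $S'$ preserves the class of a point. It thus induces a Galois equivariant Hodge isometry on $H^2$. A sign and a unique element of the Weyl group make this isometry preserve ample cones, and by uniqueness it stays equivariant. The Torelli theorem gives a unique isomorphism inducing it, which therefore descends to $k$.

Let $\Psi:\D(S)\to\D(S')$ have kernel $\PP$. By Lemma \ref{norm} we may assume that $s$ and $s'$ correspond under $\Psi$.

\emph{Step 2: a moduli space with two Jacobian fibrations.}

We begin with an observation over $\bar k$. Let $F$ be a simple pure one-dimensional sheaf on a K3 surface, whose Fitting support lies in a base point free system $|D|$ with $D^2=2g-2>0$. Then $F$ deforms to a line bundle on a smooth curve. Indeed, the moduli space of simple sheaves is smooth and symplectic of dimension $2g$ at $F$. The symplectic form is obtained by applying ${\rm ch}_2$ of a family to the two-form of the surface. It therefore vanishes on families supported on a fixed curve. So the fibers of the support map to $|D|=\mathbb P^g$ have dimension at most $g$, and this map is dominant.

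For divisible $j$ put $v_j=(0,jH,-j\,c_1\cdot H/\rho)$, $D=jH$ and $g=1+j^2H^2/2$. Sheaves $F$ with vector $v_j$ satisfy $\chi(\PP_y\otimes F)=0$. Let $J$ be the irreducible moduli space of line bundles on smooth curves in $|D|$ with this vector.

Fix $y$. By the Mehta--Ramanathan theorem, $\PP_y$ restricts to a semistable bundle on a smooth curve in some multiple of $|H|$. By Faltings' criterion \cite{fal}, there is a bundle $V$ on that curve with $H^*(\PP_y\otimes V)=0$. This condition is open in both $y$ and $V$, and every $V^{\oplus l}$ deforms to a stable bundle. Cover $S'$ by finitely many of these open sets and apply the observation. We find, for all sufficiently divisible $j$ and every $y$, that $H^*(\PP_y\otimes F)=0$ for general $F\in J$.

For such $F$, the complex $\Psi(F)$ is locally a generically invertible map of vector bundles in degrees $0$ and $1$. Thus $\Psi(F)[1]$ is a simple pure one-dimensional sheaf. As $F$ varies, its supports move in a system $|D'|$ without base points, and $D'^2=D^2$. The observation, applied on $S'$, shows that $\Psi[1]$ defines a birational map from $J$ to a moduli space $J'$ of line bundles on smooth curves in $|D'|$.

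Both Mukai vectors are linear in $j$. So we may assume that $D'$ is defined over $k$, that the line bundles in $J$ and $J'$ have even degrees, and that $g\equiv1\bmod N_0$. The birational map is induced by a $k$-linear equivalence. It therefore respects the symplectic forms and the gerbes obstructing a universal sheaf.

\emph{Step 3: integration.}

Spread this out and specialize to $b\in T(K)$. For the Liouville measures we obtain
\begin{equation}\label{twisted}
\int_{J(K)}\exp(2\pi i\,{\rm ob})=\int_{J'(K)}\exp(2\pi i\,{\rm ob}).
\end{equation}
On the relative Picard scheme of any degree over the smooth curves $C\in|D|$, the symplectic form pairs the vertical directions $H^1(\OO_C)$ with the base directions $H^0(N_C)\simeq H^0(\omega_C)$ by Serre duality. So the Liouville measure is the integral of Haar measures on the fibers, in a way that does not depend on the degree.

By (T2) and orthogonality of characters, the fiber of $J$ over $C$ contributes zero to \eqref{twisted} if $\Pic^1_C(K)=\emptyset$. Otherwise ${\rm ob}$ vanishes in even degrees, and the fiber contributes the volume of $\Pic^0_C(K)$. Since $\Pic_C^{g-1}(K)\neq\emptyset$, the contribution is in both cases the volume of $\Pic^{g-2}_C(K)$.

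A general subscheme $\zeta$ of length $g$ lies on a unique $C\in|D|$. The assignment $\zeta\mapsto\OO_C(D-\zeta)$ is a birational map from ${\rm Hilb}^g$ to the relative $\Pic^{g-2}$. It is the spherical twist in $\OO$ applied to $I_\zeta(D)$, so it preserves Liouville measures. Hence the two sides of \eqref{twisted} are the volumes of the two symmetric powers, up to a common universal constant.
\end{proof}

\subsection{From symmetric powers to the surface}
We now finish the proof of Theorem \ref{volumes}. The volume of a symmetric power is a polynomial in the volumes of the surface over extensions of $K$. We isolate one term by letting the residue field grow.

\emph{Normalization.} We apply weak semistable reduction \cite{AK} to both families. Over a compactified finite cover of $T$, they then have proper flat toroidal birational models with reduced fibers. Spread these out, and fix $K_0$ and $b\in T(K_0)$.

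There is an extension $L_0/K_0$, of degree bounded independently of $K_0$ and $b$, over whose integers we get normal proper models of $S_b$ and $S'_b$. Their special fibers are reduced and have geometrically irreducible components. Choose $a\in L_0^\times$ so that $as$ and $as'$ extend to sections of the log canonical sheaves, and one of them generates along some special component.

These sheaves are locally generated by forms $d\log f_1\wedge d\log f_2$. Such a form is regular at the generic points of the special fiber of any smooth model, because each $f_i$ is there a constant times a unit. Therefore $as$ and $as'$ have nonnegative order on every smooth model over every extension.

Let $N$ be a multiple of all the possible degrees $[L_0:K_0]$, and put $\varepsilon=1/(2N\cdot N!)$. Put $g_0=N$, and use Proposition \ref{sym} to choose $g_{i+1}\equiv1\bmod g_i!$ for $0\le i\le1/\varepsilon$. None of this depends on $K_0$ or $b$, so we may assume that $p$ exceeds all the $g_i$.

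For a tamely ramified $K/K_0$ with residue field $\mathbb F_q$, set
$$v(K)=|a|_K\vol(S_b(K),s),\qquad v'(K)=|a|_K\vol(S'_b(K),s'),\qquad \Delta=v-v'.$$
Implied constants below may depend on $b$ and on the ramification index of $K/K_0$. For a given index only finitely many $K$ have bounded $q$, so we may assume that $q$ is large.

All $K$ of a given index have the same maximal unramified extension. Over it, the canonical smoothening of a projective model gives a Galois equivariant weak N\'eron model \cite[Ch.~3]{BLR}, which descends to each $K$. The Lang--Weil estimate gives
\begin{equation}\label{neron}
v(K)=\sum_{V}q^{-o(V)}\big(1+O(q^{-1/2})\big).
\end{equation}
Here $V$ runs over the special components fixed by Frobenius, and $o(V)\in\frac1N\ZZ_{\ge0}$ is the order of $as$ along $V$. The same holds for $v'$.

Let $\nu(K)\le0$ be the largest exponent $-o(V)$ occurring for either surface, or $-\infty$ if there is none. Then $\max(v,v')\asymp q^{\nu(K)}$. Our choice of $a$ and Hensel's lemma give $\nu(KL_0)=0$.

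\begin{lemma}\label{boot}
Let $\delta\in\varepsilon\ZZ$. If $\Delta(K)=O(q^\delta)$ for all tame $K/K_0$, then $\Delta(K)=O(q^{\delta-\varepsilon})$ for all tame $K/K_0$.
\end{lemma}

\begin{proof}
For an extension $L/K$ of degree less than $p$, write $e$ and $f$ for its ramification index and residue degree. Its discriminant has absolute value $q^{-f(e-1)}$. Put
$$w_l=\sum_{[L:K]=l}\frac{q^{-f(e-1)}\,v(L)}{\#\Aut(L/K)},\qquad \sum_gP_g(w)z^g=\exp\Big(\sum_lw_lz^l\Big),$$
and define $w'_l$ in the same way. A reduced zero-cycle is a point with values in an \'etale algebra, and each of the two coordinates contributes the square root of the discriminant to the Jacobian. Hence $P_g(w)=|a|_K^g\vol((\Sym^gS_b)(K))$ for $g<p$; compare \cite{WY}.

Define
$$\lambda_i=\max_{[L:K]\le g_i}\frac{\nu(L)+1}{e}-1 .$$
Taking $L=KL_0$ shows that $1/N\le\lambda_i+1\le1$. So the maximum is attained with $e\le N$, and $\lambda_i\in\varepsilon\ZZ$. The sequence is nondecreasing, hence $\lambda_i=\lambda_{i+1}=:\lambda$ for some $i\le1/\varepsilon$. Put $g=g_{i+1}$. Then $\max(w_l,w'_l)=O(q^{l\lambda})$ for all $l\le g$, and this order is attained for some $l\le g_i$. That $l$ divides $g-1$.

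By Proposition \ref{sym} and the identity $\partial P_g/\partial w_l=P_{g-l}$,
$$0=\sum_{l\le g}(w_l-w'_l)Q_l,\qquad Q_l=\int_0^1P_{g-l}\big(xw+(1-x)w'\big)\,dx .$$
The polynomials have positive coefficients, so $0\le Q_l=O(q^{(g-l)\lambda})$. By the divisibility just noted, $Q_1\asymp q^{(g-1)\lambda}$. Dividing by $q^{(g-1)\lambda}$ gives
\begin{equation}\label{relation}
\sum_{[L:K]\le g}c_L\,q^{-f(e-1)-(ef-1)\lambda}\,\Delta(L)=0,\qquad 0\le c_L=O(1),\quad c_K\asymp1 .
\end{equation}

If $\lambda<\delta$, then $|\Delta(K)|\le\max(w_1,w'_1)=O(q^{\delta-\varepsilon})$ and we are done. Suppose $\lambda\ge\delta$. By hypothesis, the term of $L$ in \eqref{relation} is
$$O\big(q^{\,\delta-(f-1)(\lambda-\delta)-f(e-1)(\lambda+1)}\big).$$
This is $O(q^{\delta-\varepsilon})$ if $e>1$, and also if $f>1$ and $\lambda>\delta$. This settles the case $\lambda>\delta$.

When $\lambda=\delta$, the unramified extensions $K_f$ remain. We use induction on the order $h$ of Frobenius acting on the special components of the two models. If $\gcd(f,h)>1$, the order for $K_f$ is smaller, so by induction its term is $O(q^{\delta-\varepsilon})$.

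If $\gcd(f,h)=1$, the fixed components for $K_f$ are the same as for $K$. They satisfy $-o(V)\le\nu(K)\le\delta$. By \eqref{neron},
$$\Delta(K_f)=\tau q^{f\delta}+O(q^{f(\delta-\varepsilon)}),$$
with an integer $\tau$ independent of $f$. These main terms all have the same sign in \eqref{relation}, and $c_K\asymp1$. Hence $\tau=O(q^{-\varepsilon})$, which proves the lemma.
\end{proof}

By \eqref{neron}, the hypothesis of the lemma holds for $\delta=0$. It therefore holds for every $\delta$. On the unramified extension of $K_0$ of degree $f$, the weak N\'eron models and the trace formula express $\Delta$ as a fixed finite sum $\sum c_i\gamma_i^f$. Such a sum can decay faster than every exponential only if it is zero. Thus $\Delta(K_0)=0$, and Theorem \ref{volumes} is proved.

\section{The stringy $E$-function}

Take a log resolution of $X$ with exceptional divisors $E_i$, discrepancies $a_i$, and open strata $E_I^\circ$. Batyrev's definition is
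$$\Est(X;u,v)=\sum_IE(E_I^\circ;u,v)\prod_{i\in I}\frac{uv-1}{(uv)^{a_i+1}-1}.$$
An integral model of $M$ defines a norm $\|\cdot\|$ on its fibers at $\bar K$-points. This gives a measure $\mu_X=|\theta|^{1/r}/\|\theta\|^{1/r}$ on $X_{\rm reg}(K)$. Its total mass is, $p$-adically \cite{ito},
\begin{equation}\label{mass}
q^{-n}\sum_I\#E_I^\circ(\mathbb F_q)\prod_{i\in I}\frac{q-1}{q^{a_i+1}-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Spread out the data of \S1, including the proper varieties $W$, the isomorphisms \eqref{det}, and the bound on the length of chains within a fiber over $B$.

By Proposition \ref{forms}(1), the isomorphism \eqref{det} takes $\theta^k$ to $\theta'^k$ up to a unit of $R$, whenever $W$ meets $U\times U'$. Hence $\|\theta\|(x)=\|\theta'\|(y)$ for every $\bar K$-point $(x,y)$ of $Z\cap(U\times U')$. The fibers are connected by chains, so both norms equal one and the same function $\phi(b)$ of the point of $B$. By Fubini's theorem, the mass of $\mu_X$ is
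$$\int_{B(K)}\phi(b)^{-1/r}\Big(\int_{U_b(K)}|t|^{1/m}\Big)\,|\beta| .$$

A smooth $K$-point of $U_b$ lifts to the cover $\xi^m=ct$ for exactly one class $c\in K^\times/K^{\times m}$. So the inner integral is
$$\frac1{\#\mu_m(K)}\sum_{c}|c|^{-1/m}\vol(S_{b,c}(K),s).$$
For $b$ outside a proper closed subset we can choose the representatives with $(b,c)\in T(K)$. The same formulas hold for $Y$. Theorem \ref{volumes} now shows that \eqref{mass} is the same for $X$ and $Y$.

We conclude by the method of \cite{ito}. We may assume that the closed strata are smooth and projective over $R$. Specializing $R$ to a number field then leaves their Hodge numbers unchanged. Replace $q$ by $z^r$ in the difference of the two expressions \eqref{mass}, and clear denominators. The result has the form
$$\sum_{j=0}^{r-1}z^j\,\#A_j(\mathbb F_q),$$
where each $A_j$ is an integral combination of products of closed strata with affine spaces.

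At a prime of degree one, $1,z,\dots,z^{r-1}$ are linearly independent over $\QQ$, since $z=p^{1/r}$. So $\#A_j(\mathbb F_p)=0$ at almost all such primes, and these have density one. By Chebotarev's theorem, the virtual $\ell$-adic cohomology of $A_j$ is zero. Frobenius weights and the Hodge--Tate decomposition then give $E(A_j;u,v)=0$. Substituting $z=(uv)^{1/r}$ yields $\Est(X)=\Est(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orb}]
By Kawamata's representability theorem (see \cite{popa}), the equivalence is a Fourier--Mukai transform, so it lifts to the dg categories. Theorem \ref{main} applies with $X^\circ=X$ and $Y^\circ=Y$. By \cite{yas}, $\Est(X)=\sum(-1)^{p-q}h^{p,q}_{\rm orb}(\X)u^pv^q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
The dg categories $\Perf(X)$ and $\Perf(Y)$ are quasi-equivalent, and so are the dg singularity categories \cite[\S2]{kon}. By Theorem \ref{main}(i) we may assume $K_X\equiv0$ and $K_Y\equiv0$.

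Suppose one of the two varieties is irregular. Its Albanese map is \'etale locally a product and its singularities are isolated, so it is smooth. Then both varieties are smooth, and \cite{PS} applies.

Otherwise we use \cite[Theorem 1.1]{kon}: derived equivalent projective threefolds with rational singularities and equal irregularity have the same mixed Hodge numbers. Thus $E(X)=E(Y)$. The difference $\Est(X)-E(X)$ is a sum of terms depending only on the germs at the singular points, which are isolated hypersurface singularities. By Hua--Keller \cite{HK}, ${\rm HH}^0$ of the dg singularity category is the product of their Tyurina algebras. By the Mather--Yau theorem these algebras determine the germs, so the sums for $X$ and $Y$ agree.
\end{proof}

\section{Further remarks and problems}

\noindent{\bf Leaves of higher dimension.}
Popa's questions remain open in general. Sections 1 and 3 use the hypotheses of Theorem \ref{main} only to place general leaves in the orbifold locus and to identify their canonical covers. An extension of Theorem \ref{volumes} to other smooth projective varieties with trivial canonical bundle would therefore extend Theorem \ref{main} to smooth leaves with those covers. The first missing case is that of Calabi--Yau threefolds with bad reduction, where we have no substitute for the Jacobian fibrations of \S2.3.

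\smallskip
\noindent{\bf Other categories.}
Condition (c) excludes categorical resolutions that are only weakly crepant, in the sense that the Serre functor is prescribed only on $\Perf(X)$. Such resolutions arise, for instance, at ordinary double points of large odd dimension. Does Theorem \ref{main} hold for them? One would need to control the parts of $Z$ lying over the singular loci.

\end{document}
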